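\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\mf}{\mathfrak}
\newcommand{\sca}{\mathcal S}
\newcommand{\xca}{\mathcal X}
\newcommand{\kca}{\mathcal K}
\newcommand{\cca}{\mathcal C}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Uniform soliton resolution for homogeneous Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E20, 53C30}

\begin{document}

\begin{abstract}
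We prove that every homogeneous Ricci flow, rescaled by the elapsed time, is close to an expanding solvsoliton outside a bounded number of time intervals of bounded logarithmic length. The bounds depend neither on the homogeneous space nor on the initial metric.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g(t))$ solve Hamilton's Ricci flow equation \cite{Ham}
\[
\frac{\partial}{\partial t}g(t)=-2\Ric_{g(t)},
\]
and assume that each $g(t)$ is homogeneous. One would like to describe such a solution in terms of self-similar ones, both near the ends of its interval of definition and in between.

Much is known about the ends. R. Lafuente proved in \cite{Laf} that the scalar curvature $R$ blows up at forward and backward finite-time singularities, and deduced that homogeneous flows on $\RR^n$ are immortal. C. B\"ohm showed in \cite{Bo} that forward singularities are of Type I and that immortal solutions are of Type III. Dimensional constants for these estimates were obtained in \cite{BLS}. After work of J. Lott \cite{Lot} in low dimensions and of J. Lauret \cite{L3} on nilmanifolds, B\"ohm and Lafuente proved in \cite{BL1} that blow-downs of immortal solutions subconverge to expanding solitons. Recently H. Chen, Z. Chen and F. Zhu \cite{CCZ} proved that simply connected immortal solutions live on $\RR^n$, and that their blow-downs converge to a single solvsoliton.

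These convergence theorems concern one solution at a time, and they cannot have a uniform rate. A solution may stay near one soliton for an arbitrarily long time and then move to another. It may even return to a soliton that it has already left (Remark \ref{cycle}). The question is whether this can happen arbitrarily often in a fixed dimension, and whether a passage can be arbitrarily slow. Our main result excludes both possibilities.

Let $\sca=\sca_n$ be the set of \emph{solvsolitons} with constant $-\frac12$, up to isometry. These are the left-invariant metrics on simply connected solvable Lie groups of dimension $n$ for which $\Ric+\frac12I$ is a derivation; flat $\RR^n$ is included. For locally homogeneous metrics put
\[
\dist(g,g')=\min\sum_{k\ge0}2^{-k}\min\big\{1,|\nabla^k\Rm_g-\nabla^k\Rm_{g'}|\big\},
\]
where the first minimum is over the linear isometries between tangent spaces.

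\begin{theorem}\label{main}
For every $n$ there is an integer $N=N(n)$, and for every $\varepsilon>0$ there is $\Lambda=\Lambda(n,\varepsilon)$, with the following property. If $(M^n,g(t))$, $t\in(0,T)$, $T\le\infty$, is any homogeneous Ricci flow, then there are times $t_1,\dots,t_N$ such that
\[
\dist\big(t^{-1}g(t),\sca\big)\le\varepsilon\qquad\text{for all}\quad t\in(0,T)\setminus\bigcup_{k=1}^N[\Lambda^{-1}t_k,\Lambda t_k].
\]
\end{theorem}

There is no assumption on the transitive group, on the topology of $M$, or on collapsing. The solution may be singular at both ends. In particular, blow-ups at a backward singularity subconverge to solvsolitons (compare \cite{CS} in dimension three). For the scalar curvature we obtain the following quantization, which applies for instance to compact homogeneous spaces, semisimple groups and nilmanifolds.

\begin{corollary}\label{quant}
There is a finite set $\kca_n$ of rational numbers with the following property. If the flow in Theorem \ref{main} is invariant under a closed, transitive, unimodular group, then $-tR(g(t))$ lies within $\varepsilon$ of $\kca_n$ outside $N+1$ intervals whose logarithmic length is bounded in terms of $n$ and $\varepsilon$.
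\end{corollary}

Bounds on the number of bad scales usually come from a bounded monotone quantity, as in \cite{CN}. Here no continuous function of the rescaled geometry is strictly monotone away from solitons, because of the returns just mentioned. Our main tool is instead the limit of the isometry groups. We show that along a long stretch near $\sca$, a short isometry whose adjoint eigenvalues have modulus one acquires an almost fixed point. It follows that the isotropy rank of the limit group cannot decrease from one passage to the next. If it does not increase, then the passage takes place on a solvable group of real type. There the Lyapunov function of \cite{BL1,BL2} forces a second discrete invariant to increase.

The convergence theorem of \cite{CCZ} is an input to the proof. It requires global homogeneity, which collapsed limits may lack. We therefore also prove that the limits which occur are globally homogeneous (Proposition \ref{global}).

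\section{Preliminaries}

A linear map is called \emph{neutral} if all its eigenvalues have modulus one. The symmetric part of an endomorphism $E$ is denoted by $S(E)$. If a closed group of isometries acts transitively on a manifold diffeomorphic to $\RR^n$, then its isotropy groups are maximal compact subgroups. Hence each of its compact subgroups fixes a point.

\subsection{Limits of homogeneous Ricci flows}\label{limits}
By \cite{BLS}, a homogeneous flow on $[a,b]$ satisfies $|\Rm|(b)\le C(n)\max\{(b-a)^{-1},R(b)-R(a)\}$. On $(0,T)$, the inequality $R'\ge\frac2nR^2$ gives $-\frac n{2t}\le R\le\frac n{2(T-t)}$. Together with Shi's estimates this yields
\begin{equation}\label{III}
|\nabla^k\Rm|\le C(n,k)\,t^{-1-k/2},\qquad 0<t\le T/2.
\end{equation}

Consider homogeneous flows $(M_i,g_i(t))$ on $(0,T_i)$ with $T_i\to\infty$, and pull them back by the exponential map of $g_i(1)$ to a fixed small ball. A subsequence converges smoothly to a locally homogeneous flow $g(t)$, $t\in(0,\infty)$. Let $\xca$ be the set of all germs $g(1)$ obtained in this way, up to local isometry. These germs are analytic, so $(\xca,\dist)$ is a compact metric space.

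For any transitive algebra of Killing fields, the flow is an ODE on invariant inner products. Thus $g(1)$ determines $g(t)$, and all the $g(t)$ have the same local isometries. Therefore
\[
\sigma_s:g(1)\longmapsto e^{-s}g(e^s)
\]
is a continuous flow on $\xca$, and it fixes every point of $\sca$.

By \cite{L2}, every solvsoliton is isometric to one on a \emph{completely solvable} group, meaning that each $\ad X$ has real spectrum. The bracket $\mu$ of the latter satisfies $\frac14|\mu|^2\le-R\le\frac n2$, so $\sca$ is compact.

Let $\mf g$ be the algebra of all Killing fields of $x\in\xca$, and let $\mf k$ be the isotropy subalgebra. We call $x$ \emph{global} if $\mf k$ generates a closed subgroup $K$ of the simply connected group $G$ with Lie algebra $\mf g$. In that case we identify $x$ with $G/K$.

\begin{theorem}\cite{CCZ}\label{CCZ}
If $x\in\xca$ is global, then $G/K$ is diffeomorphic to $\RR^n$, and $\sigma_sx$ converges to a point of $\sca$ as $s\to\infty$.
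\end{theorem}

We measure Killing fields at the base point by the scale-invariant norm
\[
\|X\|_t^2=t^{-1}|X|^2_{g(t)}+|\nabla X|^2_{g(t)} .
\]
Let $\mf g_i$ be transitive algebras of Killing fields along a convergent sequence. Orthonormal bases subconverge, together with their structure constants, to a basis of an algebra $\mf g_\infty$ of Killing fields. This algebra need not be transitive. However, the local isometries generated by $\mf g_i$ subconverge as well. If the limit is global, this gives the following fact.
\begin{itemize}
\item[$(*)$] There is a transitive group of isometries which normalizes $\mf g_\infty$ and acts on it by limits of automorphisms of the $\mf g_i$.
\end{itemize}

\subsection{Limits of isometry groups}\label{groups}
Suppose that the limit of the $M_i$ above is a global space $M\simeq\RR^n$ with base point $p$. Transfer the paths $s\mapsto sy$, $y\in\RR^n$, to $M_i$ by Cartan development, and let $\phi_i(y)$ be the endpoint. The curvature tensors and their derivatives converge in parallel frames along corresponding paths, as one sees by covering each path with small balls. Hence $\phi_i^*g_i(t)\to g(t)$ smoothly on compact sets.

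Let $G_i$ be closed, connected, transitive groups of isometries of $M_i$. A \emph{lift} of $\gamma\in G_i$ is a map $\tilde\gamma$ between large balls of $M$ such that $\phi_i\tilde\gamma=\gamma\phi_i$. Each path of bounded length from $\phi_i(p)$ to $\gamma\phi_i(p)$ determines a lift, and lifts are isometric for $\phi_i^*g_i(t)$.

As in equivariant Gromov--Hausdorff convergence \cite{FY}, after passing to a subsequence there is a closed transitive group $G_\infty$ of isometries of $M$ with two properties. Each of its elements is a limit of lifts, and each sequence of lifts moving $p$ by a bounded amount subconverges to one of its elements. The group $G_\infty$ has finitely many components, and its Lie algebra $\mf l$ contains $\mf g_\infty$ as an ideal. If $\tilde\gamma_i\to\gamma$, then $\Ad\gamma_i\to\Ad\gamma|_{\mf g_\infty}$.

The next two lemmas compare the spectra on $\mf g_\infty$, on $\mf l$, and on the full isometry algebra. The first uses iterated commutators in the manner of Zassenhaus.

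\begin{lemma}\label{unip}
The identity component of $G_\infty$ acts unipotently on $\mf l/\mf g_\infty$.
\end{lemma}

\begin{proof}
Otherwise there is $u\in G_\infty$, close to the identity, such that $Q=\Ad u-I$ is not nilpotent on $\mf l/\mf g_\infty$. Split this space as $\mf q_1\oplus\mf q_0$, with $Q$ invertible on $\mf q_1\neq0$ and nilpotent on $\mf q_0$. Choose $a>0$ and norms such that
\[
2a|Y|\le|QY|\le\tfrac12|Y|\ \text{ on }\mf q_1,\qquad |QY|\le a|Y|\ \text{ on }\mf q_0 .
\]
In a fixed chart at $p$, identify Killing fields with their $1$-jets. Write the space of jets as $\mf q_1\oplus\mf q_0\oplus\mf g_\infty\oplus W$, where the first three summands add up to $\mf l$, and give it the maximum norm.

For a lift $w$ near the identity, let $j(w)$ be the jet of $w-\mathrm{id}$, and let $j_1(w)$ be its $\mf q_1$-component. Call $w$ \emph{good} if $0<|j(w)|=|j_1(w)|\le\eta$. We claim that, for small $\eta$ and large $i$, each good lift $w$ gives rise to a good lift $w'$ with $|j(w')|\le\frac34|j(w)|$.

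If not, take counterexamples $w_i$ with $i\to\infty$ and $r_i=|j(w_i)|\to0$. An isometry depends smoothly on its $1$-jet, uniformly in $i$. So $(w_i-\mathrm{id})/r_i$ subconverges smoothly to a Killing field $Y$. We have $Y\in\mf l$, because $w_i^{[s/r_i]}\to\exp sY$. Its components satisfy $|Y_0|\le|Y_1|=1$.

Take lifts $u_i\to u$, and $Z_i\in\mf g_i$ converging to the $\mf g_\infty$-component of $(\Ad u-I)Y$. Then
\[
w_i'=u_iw_iu_i^{-1}w_i^{-1}\exp(-r_iZ_i)
\]
satisfies $j(w'_i)/r_i\to QY_1+QY_0$. Since $|QY_0|<|QY_1|\le\frac12$, the claim follows.

Good lifts exist for large $i$: approximate $\exp Y$ for a small nonzero $Y\in\mf q_1$. Fix such an $i$. The claim gives good lifts tending to the identity. The directions of their jets accumulate in $\mf g_i$. But $\mf g_i$ is close to $\mf g_\infty$, so it meets the cone $|j|=|j_1|$ only at the origin. This is a contradiction.
\end{proof}

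\begin{lemma}\label{neutral}
Let $G$ be a closed connected group of isometries with Lie algebra $\mf g$, and let $\mf l\subset\mf g$ be a transitive subalgebra. If $\gamma\in G$ normalizes $\mf l$ and $\Ad\gamma$ is neutral on $\mf l$, then it is neutral on $\mf g$.
\end{lemma}

\begin{proof}
The logarithm $E$ of the hyperbolic Jordan component of $\Ad\gamma$ is a real diagonalizable derivation. It vanishes on $\mf l$ and on the center of $\mf g$. It therefore commutes with $\Ad L$, where $L$ is the subgroup generated by $\mf l$. Since $G=KL$ with $K$ compact, the conjugates of $E$ under $\Ad G$ are bounded.

Suppose that $EX=\lambda X$ with $\lambda\ne0$. Then $e^{s\ad X}Ee^{-s\ad X}=E-s\lambda\ad X$. Hence $X$ is central, and so $X=0$.
\end{proof}

\section{Isometries along an expanding soliton}\label{sol}

In this section $(M,g(t))$ is the flow of a point of $\sca$, and $p\in M$. We write $G$ for the identity component of its isometry group and $K$ for the isotropy at $p$.

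By \cite{Jab} and the structure theorem of \cite{LL}, we have $\mf g=\mf u\ltimes_\theta\mf n$, where $\mf n$ is the nilradical and $\mf u\supset\mf k$ is reductive. Moreover, the following hold.
\begin{itemize}
\item[(s1)] $\Ric_{U/K}(Y,Y)=-\frac12|Y|^2+|S(\theta Y)|^2$.
\item[(s2)] $\sum[\theta Y_i,(\theta Y_i)^t]=0$ for an orthonormal basis of the reductive complement of $\mf k$ in $\mf u$.
\item[(s3)] $\Ric=-\frac12I+S(D_0-\ad H)$ on $\mf g/\mf k$. Here $H\in\mf u$ is dual to $\tr\ad$. The derivation $D_0$ vanishes on $\mf u$ and equals $\Ric_{\mf n}+\frac12I>0$ on $\mf n$.
\end{itemize}
These data are canonical, so the full isotropy group $\hat K$ preserves them. For flat $\RR^n$ they hold with $\mf u=\mf{so}(n)$.

\begin{lemma}\label{Q0}
Let $\cca$ be a compact set of commuting isometries of $M$ which are neutral on $\mf g$. For every $a>0$ there are $t\ge2$ and $y\in M$ such that each element of $\cca$ moves $y$ by less than $a$ in the metric $g(t)/t$.
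\end{lemma}

\begin{proof}
We first identify $U/K$. Write $\mf u=\mf u_{nc}\oplus\mf u_c\oplus\mf z$ for the noncompact semisimple, compact semisimple and central parts. Let $\mf z_e\subset\mf z$ consist of those $Y$ for which $\theta Y$ has imaginary spectrum. Then $\mf k\subset\mf c\oplus\mf u_c\oplus\mf z_e$ for some maximal compactly embedded subalgebra $\mf c\subset\mf u_{nc}$. Let $X$ be the symmetric space of $(\mf u_{nc},\mf c)$. We check that this inclusion is an equality.

First, $\mf u_c\subset\mf k$, because $U/K$ is contractible. Next, (s2) implies that the transpose of an operator commuting with $\theta(\mf u)$ also commutes with $\theta(\mf u)$. So $\theta Y$ is normal for $Y\in\mf z$, and skew for $Y\in\mf z_e$. A central field has constant length, hence nonnegative Ricci curvature. Thus (s1) gives $\mf z_e\subset\mf k$.

Finally, project a transitive completely solvable subalgebra of $\mf g$ to $\mf s'\subset\mf u_{nc}$. An element of $\mf s'\cap\mf c$ is semisimple, and its spectrum on $\mf s'$ is both real and imaginary. It therefore centralizes $\mf s'$. Since $\mf s'$ is transitive on $X$, the element is zero. Hence $\dim\mf s'=\dim X$, and $\mf k$ projects onto $\mf c$.

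It follows that $\Sigma=U\cdot p$ is the Hadamard manifold $X\times(\mf z/\mf z_e)$. Let $u\in U$ be neutral on $\mf g$. Its $\mf u_{nc}$-component has trivial hyperbolic part, and then its central component lies in $\exp\mf z_e$. So the infimum of the displacement of $u$ on $\Sigma$ is zero.

Write each isometry as $\nu u$, with $\nu\in\exp\mf n$ and $u\in U\hat K$. By (s3), $(M,e^{-s}g(e^s))$ is isometric to $(M,g(1))$ by a map which conjugates $\nu u$ to $e^{-sD_0}(\nu)u$. Indeed, the term $\ad H$ only contributes a conjugation by $\exp sH$. As $s\to\infty$, the conjugate tends to $u$, uniformly on $\cca$. We may therefore assume that $\cca\subset U\hat K$, and look for an almost fixed point in $\Sigma$.

The closed abelian group $A$ generated by $\cca$ consists of neutral elements. It has a finitely generated, discrete, cocompact subgroup $\Gamma\subset U$. Let $\Omega$ be a bounded fundamental domain for $\Gamma$, and choose a finite set $\Gamma_0\subset\Gamma$ with $\cca\Omega\subset\Gamma_0\Omega$.

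The sublevel sets of the displacement of each element of $\Gamma_0$ are convex and $A$-invariant. Projecting successively to them, we find $y_0\in\Sigma$ which is moved by less than $a$ by all of $\Gamma_0$. Push the Haar measure of $\Omega$ forward to $\Omega y_0$, and let $y$ be its center of mass. For $\gamma\in\cca$, the set $\gamma\Omega$ is obtained from $\Omega$ by cutting it into pieces and translating these by elements of $\Gamma_0$. Since $A$ is abelian, each piece of mass moves by less than $a$. Hence so does $y$.
\end{proof}

\begin{lemma}\label{Q1}
Let $\mf l\subset\mf g$ be transitive, and let $Y_1,\dots,Y_m\in\mf l$ commute and be $\ad$-nilpotent on $\mf l$. For every $a>0$ there are $t\ge2$ and a point at which $\|Y_b\|_t<a$ for all $b$.
\end{lemma}

\begin{proof}
By Lemma \ref{neutral}, we can apply Lemma \ref{Q0} to $\{\exp\sum s_bY_b:|s_b|\le1\}$. We obtain $(t_i,y_i)$ at which the displacements tend to zero. Identify $(M,g(t_i)/t_i,y_i)$ with $(M,g(1),p)$, and let $\mf l_i$ and $Y^i$ be the images of $\mf l$ and of one of the $Y_b$.

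If $\|Y^i\|$ does not tend to zero, then $Y^i/\|Y^i\|$ subconverges to some $Y\ne0$ with $Y(p)=0$. The map $\ad Y$ is nilpotent on $\mf l_\infty$. It is then nilpotent on the normalizer of $\mf l_\infty$, which is transitive by $(*)$. But on the quotient $T_pM$ of that normalizer it induces the nonzero skew map $-\nabla Y$. This is a contradiction.
\end{proof}

The following estimate is the key to Theorem \ref{main}. For an isometry $\gamma$ of a homogeneous flow, let $\ell_t(\gamma)$ be the infimum of its displacement in the metric $g(t)/t$.

\begin{proposition}\label{contract}
There are $\delta_0>0$ and $A\ge2$, depending only on $n$, with the following property. Let $g(t)$ be a homogeneous flow on $(0,T)$, with $T\ge1/\delta_0$ and $\dist(g(1),\sca)\le\delta_0$. Let $\gamma$ lie in the identity component of its isometry group, and let $0<\eta\le1$. Suppose that
\[
\ell_1(\gamma)<\eta,\qquad \big|\log|\lambda|\big|\le\delta_0\eta\quad\text{for all eigenvalues $\lambda$ of }\Ad\gamma .
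\]
Then $\ell_t(\gamma)<\eta/2$ for some $t\in[2,A]$.
\end{proposition}

\begin{proof}
Take counterexamples with $\delta_0\to0$ and $A\to\infty$, based at points which $\gamma_i$ moves by less than $\eta_i$. They subconverge to a point of $\sca$, as in Section \ref{groups}. Let $\tilde\gamma_i$ be the lift given by a shortest path, and put $m_i=[1/\eta_i]$.

The sets $\{\tilde\gamma_i^k:|k|\le m_i\}$ subconverge to a compact set $\cca\subset G_\infty$ of commuting isometries. These are neutral on $\mf g_\infty$. Applying Lemmas \ref{unip} and \ref{neutral} to suitable powers, we see that they are neutral on the full isometry algebra.

Let $a$ be small, and take $t$ and $y$ from Lemma \ref{Q0}. For large $i$, the points $\tilde\gamma_i^ky$, $0\le k\le m_i$, lie within $2a$ of $y$ in the metric $\phi_i^*g_i(t)/t$. The uniform measure on the first $m_i$ of them differs from its image under $\tilde\gamma_i$ by moving mass $1/m_i$ through distance at most $2a$. So its center of mass is moved by at most $4a/m_i\le8a\eta_i<\eta_i/2$. This is a contradiction.
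\end{proof}

\section{Global homogeneity of the limits}

\begin{proposition}\label{global}
Every point of $\xca$ is global.
\end{proposition}

\begin{proof}
Suppose not. Among the points which are not global, choose $x$ with $\dim\mf g$ maximal and, subject to this, with $\dim\Aut(\mf g,\mf k)$ maximal.

\emph{Step 1: a central Killing field.} The local isometries fixing the base point form a compact group with Lie algebra $\mf k$, so $\Ad K$ is compact. Hence the closure $\bar K$ of $K$ in the simply connected group $G$ has Lie algebra $\mf k\oplus\mf z$, with $\mf z\ne0$ central in $\mf g$.

Write $\bar K=C_0\times\RR^m$ with $C_0$ compact. The projection of $K$ to $\RR^m$ is dense, hence onto. Therefore
\begin{equation}\label{closure}
\bar K=KC_0 .
\end{equation}
The identity component of $\Aut(\mf g,\mf k)$ acts on $C_0$ by inner automorphisms. By \eqref{closure} it acts trivially on $\mf z$. So a nonzero $Z\in\mf z$ has a finite orbit under the algebraic group $\Aut(\mf g,\mf k)$.

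The field $Z$ has constant length, so $\Ric(Z,Z)=|\nabla Z|^2$. Thus $|Z|_{g(t)}$ is nonincreasing, and \eqref{III} gives $\|Z\|_t\to0$ as $t\to\infty$.

\emph{Step 2: most times are close to $\sca$.} Suppose that a limit $x'=\lim\sigma_{s_i}x$, with $s_i\to\infty$, is not global. By maximality, its algebra of Killing fields is $\mf g_\infty$. In orthonormal bases adapted to $\mf k$, the brackets of $\mf g$ lie in a single orbit of the stabilizer of $\mf k$ in $\mathrm{GL}(\mf g)$, and they converge to the bracket of $\mf g_\infty$.

Orbits in the boundary have larger stabilizers. By the second maximality condition, the limit lies in the orbit itself. Orbits are embedded, so up to $\Aut(\mf g,\mf k)$ the norms $\|\cdot\|_{e^{s_i}}$ are uniformly equivalent. This contradicts Step 1.

All such limits are therefore global. By Theorem \ref{CCZ} and dominated convergence, every $\sigma$-invariant probability measure on the set of these limits is supported in $\sca$. Apply this to the limits of time averages along the orbit of $x$. It follows that for each $\delta>0$, the set of $s\ge0$ with $\dist(\sigma_sx,\sca)>\delta$ has density zero.

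\emph{Step 3: a maximal compact subgroup becomes bounded.} Let $C$ be a maximal compact subgroup of $G$. It is simply connected and semisimple. Fix a basis $X_b$ of its Lie algebra and put
\[
\eta(s)=\inf_{\alpha\in\Aut(\mf g)}\ \sum_b\|\alpha X_b\|_{e^s} .
\]
By \eqref{III}, $\eta$ changes at most at a fixed exponential rate. We claim that there are $\delta,\eta_0,A'$ such that, whenever $\dist(\sigma_sx,\sca)\le\delta$ and $\eta(s)\ge\eta_0$, we have $\eta(s')\le\frac12\eta(s)$ for some $s'$ with $\log2\le s'-s\le A'$.

Indeed, suppose that $\sigma_{s_i}x$ tends to a point of $\sca$ and $\eta(s_i)\to\infty$. For almost minimizing $\alpha_i$, the fields $\alpha_iX_b/\eta(s_i)$ subconverge to commuting fields $Y_b\in\mf g_\infty$. These are $\ad$-nilpotent on $\mf g_\infty$, hence on its transitive normalizer. Lemma \ref{Q1} makes their norms arbitrarily small at some point and some time $t\ge2$. By $(*)$, the change of point is a limit of automorphisms of $\mf g$. This proves the claim.

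It follows that there are $s_i\to\infty$ with $\dist(\sigma_{s_i}x,\sca)\to0$ and $\eta(s_i)<\eta_0$. Otherwise, after decreasing $\delta$, the claim would apply at every large $s$ with $\dist(\sigma_sx,\sca)\le\delta$. The remaining times have density zero, so iterating the claim would make $\eta$ tend to zero along such $s$. This is absurd.

\emph{Step 4: a fixed point.} Along the sequence just found, the fields $\alpha_iX_b$ subconverge to the generators of an isometric action of $C$ on a solvsoliton. This action fixes a point. By $(*)$ we may assume that it is the base point.

Since $C$ is compact and simply connected, for large $i$ the fields $\alpha_iX_b$ integrate to an orbit map from all of $C$ into a small ball (Reeb stability). They vanish at the center of mass of this orbit. By local homogeneity, $K$ contains a maximal compact subgroup of $G$. That subgroup must be $C_0$, and \eqref{closure} gives $\bar K=K$. This is a contradiction.
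\end{proof}

\section{Solvmanifolds of real type}

This section follows ideas of \cite{BL1,BL2}. The point is to control solutions on $(0,\infty)$ at both ends, with a threshold depending only on $n$.

Let $\mf s$ be a solvable Lie algebra with an inner product. Let $\mu$ be its bracket in an orthonormal basis, $B$ its Killing form, and $H$ the vector dual to $\tr\ad$. Write $\pi(E)\mu=E\mu-\mu(E\cdot,\cdot)-\mu(\cdot,E\cdot)$. Then $\Ric=\Ric^*-S(\ad H)$, where
\[
\tr(\Ric^*E)=\tfrac14\langle\pi(E)\mu,\mu\rangle-\tfrac12\tr(BE).
\]
Put $F=-\tr\Ric^*=-R-|H|^2$. Up to automorphisms, the Ricci flow is $\partial_tg=-2\Ric^*$, and along it $F'=-2|\Ric^*|^2$. By \cite{PS}, $|H|$ is the Cheeger constant of the simply connected group. So $F$ depends only on the Riemannian manifold.

\begin{lemma}\label{cont}
$F$ is continuous on the set of solvmanifolds in $\xca$.
\end{lemma}

\begin{proof}
Apply Section \ref{groups} to simply transitive solvable groups $G_i$. By Lemma \ref{unip}, $\mf l$ is solvable, and $\tr\ad$ is the same on $\mf l$ as on $\mf g_\infty$.

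The functions $f_i=\log\det\Ad$ on $M_i=G_i$ have $|\nabla f_i|=|H_i|$ and constant Laplacian of size $|H_i|^2\le-R$. So they converge smoothly to the corresponding function of $G_\infty$. A complement of the isotropy algebra in $\mf l$ which contains the nilradical generates a simply transitive solvable group with the same function. Hence $|H_i|\to|H|$.
\end{proof}

We recall the stratification of nilpotent brackets \cite{L1,BL3}. For a diagonal matrix $D$, let $V_D^{\ge0}$ be the sum of the nonnegative eigenspaces of $\pi(D)$, and let $p_D$ be the projection onto $\ker\pi(D)$. To each nilpotent Lie algebra $\mf n$ of dimension $m$ there corresponds a positive diagonal matrix $D$ with nondecreasing entries and $\tr D^2=\frac12\tr D$. It is taken from a finite set of rational matrices. It equals $\frac12(I+\beta/|\beta|^2)$ for the stratum label $\beta$, and $\frac12I$ if $\mf n$ is abelian.

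Put $\kappa(\mf n)=\frac m2-\tr D$. If $\mf n$ is not abelian, the following hold.
\begin{itemize}
\item[(g1)] $\kappa(\mf n)$ is the supremum of $R^2/2|\Ric|^2$ over all inner products on $\mf n$.
\item[(g2)] In a suitable basis the bracket $\nu$ lies in $V_D^{\ge0}$, and every derivation preserves each of the subspaces $\bigoplus_{d\ge a}\ker(D-d)$.
\item[(g3)] Let $\capa\nu'=\inf_h|h\cdot p_D\nu'|^2$, where $h$ ranges over the connected group with Lie algebra $\{E:[E,D]=0,\ \tr E(D-\frac12I)=0\}$. Then $\capa\nu>0$. A nilpotent Lie bracket $\nu'\in V_D^{\ge0}$ with $\capa\nu'=0$ has $\kappa(\nu')<\kappa(\mf n)$.
\end{itemize}
By the theory of minimal vectors \cite{RS}, $\capa$ is continuous. It equals $|\nu'|^2$ when $\pi(D)\nu'=0$ and $\Ric_{\nu'}=D-\frac12I$.

If $\mf n\supset[\mf s,\mf s]$ is a nilpotent ideal of codimension $k$, put $\kappa(\mf s,\mf n)=\kappa(\mf n)+\frac k2$. Let $\kca_n$ be the finite set of all numbers $\kappa(\mf n)+\frac k2$ with $\dim\mf n+k=n$.

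Complete the basis in (g2) by $k$ initial vectors, and extend $D$ by zero on them. Given an inner product, orthonormalize this basis starting from the last vector. In the resulting basis $e_i$ we have $\mu\in V_D^{\ge0}$ and $BD=0$. With $P_0=D-\frac12I$ and $\kappa=\kappa(\mf s,\mf n)=-\tr P_0=2|P_0|^2$, we get
\begin{equation}\label{CS}
\langle\Ric^*,D\rangle\ge0,\qquad F=2\langle\Ric^*,P_0\rangle-2\langle\Ric^*,D\rangle\le\sqrt{2\kappa}\,|\Ric^*| .
\end{equation}
The first inequality is an equality only if $D$ is a derivation. Writing $E_i=\ad e_i|_{\mf n}$, we also have
\begin{equation}\label{F}
F=\tfrac14|\nu|^2+\sum_{i\le k}|S(E_i)|^2+\tfrac14\sum_{i,j\le k}|[e_i,e_j]|^2\ge0 .
\end{equation}
Thus $\kappa F'\le-F^2$, and every solution on $(0,\infty)$ satisfies
\begin{equation}\label{upper}
tF\le\kappa(\mf s,\mf n).
\end{equation}

Following \cite{BL2}, $\mf s$ is of \emph{real type} if every $\ad X$ with purely imaginary spectrum is nilpotent. Let $\sca(\kappa)$ be the set of points of $\sca$ at which $F=\kappa$.

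\begin{proposition}\label{real}
$\sca$ is the disjoint union of the compact sets $\sca(\kappa)$, $\kappa\in\kca_n$. Moreover, there is $\delta_1=\delta_1(n)>0$ with the following property. Let $x\in\xca\setminus\sca$ have a simply transitive solvable group of real type, and suppose that $\dist(\sigma_sx,\sca(\kappa_-))\le\delta_1$ for all $s\le0$. Then $\lim_{s\to\infty}\sigma_sx$ lies in $\sca(\kappa_+)$ for some $\kappa_+>\kappa_-$.
\end{proposition}

\begin{proof}
Let $\mf s$ be of real type with nilradical $\mf n$, and put $\kappa=\kappa(\mf s,\mf n)$. We evaluate everything on $e^{-s}g(e^s)$, and write $P=\Ric^*$.

Let $b(X)$ be the sum of the squares of the real parts of the eigenvalues of $\ad X$. It is a positive definite quadratic form on $\mf s/\mf n$. So the sum of the squared moduli of these eigenvalues is at most $C(\mf s)\,b(X)$. Now $b(e_i)\le|S(E_i)|^2$ and $|E_i|^2=2|S(E_i)|^2-\tr E_i^2$. By \eqref{F} and \eqref{upper}, the brackets $\mu(s)$, $s\in\RR$, are bounded.

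Consider the following version of the Lyapunov function of \cite{BL1}:
\[
\Phi(\mu)=F-\kappa(\mf n)\log\capa\nu-\tfrac12\log\det b .
\]
The middle term is omitted if $\mf n$ is abelian. This is a continuous function with values in $(-\infty,\infty]$.

Let $a_i$ be the lengths by which one divides during the orthonormalization. By the definition of $\capa$, we have $\Phi=F-2\sum(P_0)_{ii}\log a_i+\mathrm{const}$. Since $\partial_sF=F-2|P|^2$ and $\partial_s\log a_i=-P_{ii}-\frac12$, it follows from \eqref{CS} that
\begin{equation}\label{Lyap}
\partial_s\Phi=-2|P-P_0|^2-2\langle P,D\rangle\le-2|P-P_0|^2 .
\end{equation}

We next observe that $\Phi$ takes a single value on all limits of $\mu(s)$ with $P=P_0$. At such a limit $\langle P,D\rangle=0$, so $D$ is a derivation. Hence $\mf a=\ker D$ is abelian, and $E=\ad X$ commutes with $D$ for $X\in\mf a$. Then
\[
\tfrac14|\pi(E^t)\mu|^2=\big|\tr P[E,E^t]\big|=0 .
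\]
So $E^t$ is a derivation vanishing on $\mf a$, and $E$ is normal. The equation $P=P_0$ now reads $b=\frac12I$ and $\Ric_\nu=P_0|_{\mf n}$. Therefore $F=\kappa$, $\capa\nu=4\kappa(\mf n)$ and $\det b=2^{-k}$.

Since $\Phi$ is bounded below, $P\to P_0$ along a sequence $s\to\infty$. By Lemma \ref{cont}, the forward limit lies in $\sca(\kappa)$. Completely solvable algebras are of real type, so this proves the first assertion.

Let $\vartheta$ be the smallest gap in $\kca_n$. By Lemma \ref{cont} and compactness, we can choose $\delta_1$ so that the hypothesis forces $F>\kappa_--\vartheta/2$ for $s\le0$. Then \eqref{upper} gives $\kappa_+=\kappa\ge\kappa_-$. Suppose that $\kappa=\kappa_-$.

Let $\mu'$ be a limit of $\mu(s)$ as $s\to-\infty$. It is the time-one bracket of a solution on $(0,\infty)$. By \eqref{upper}, $\kappa(\mu',\mf n')\ge\kappa$ for every nilpotent ideal $\mf n'$ containing its derived algebra. We claim that $\Phi(\mu')<\infty$. Taking $\mf n'=\mf n$ and using (g3), we see that the middle term is finite.

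If $\det b=0$ at $\mu'$, then some unit vector $X\perp\mf n$ is $\ad$-nilpotent, because the bound with $C(\mf s)$ passes to the limit. So $\mf n'=\RR X\oplus\mf n$ is a nilpotent ideal. Its bracket lies in $V_{D'}^{\ge0}$ for $D'=\operatorname{diag}(0,D|_{\mf n})$, and $\kappa(\mf n')\ge\kappa(\mf n)+\frac12$. The inequality \eqref{CS} holds on $\mf n'$ with $D'$ and with the constant $\kappa(\mf n)+\frac12$. By (g1), equality is attained at a limit of normalized brackets. That limit is a nilsoliton with derivation $D'$. This is impossible, since nilsoliton derivations are positive definite \cite{Heb}.

Thus $\Phi$ is bounded as $s\to-\infty$. By \eqref{Lyap}, $P\to P_0$ along a sequence $s\to-\infty$ as well. So $\Phi$ has the same limit at both ends, and is constant. Then $P=P_0$ and $D$ is a derivation for all $s$. Hence $x$ is fixed by $\sigma$, and lies in $\sca$ by Theorem \ref{CCZ}. This is a contradiction.
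\end{proof}

\section{The number of transitions}

We need one more algebraic fact before proving Theorem \ref{main}.

\begin{lemma}\label{rank}
Let $L$ be a closed, connected, transitive group of isometries of $M\simeq\RR^n$, with isotropy $K$. There is an integer $e(L)\ge\operatorname{rank}K$ with the following properties.
\begin{itemize}
\item[(i)] Arbitrarily close to the identity there are $\gamma\in L$ such that $\Ad\gamma$ is neutral and has $e(L)$ multiplicatively independent eigenvalues.
\item[(ii)] If $e(L)=\operatorname{rank}K$, then $L$ contains a simply transitive solvable subgroup of real type.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mf n$ be the nilradical of $\mf l$, and write $\mf l/\mf n=\mf l_{ss}\oplus\mf z$ with $\mf l_{ss}$ semisimple and $\mf z$ central. The spectrum of $\ad X$ depends only on $X$ modulo $\mf n$. Let $\mf z_e\subset\mf z$ be the subspace on which it is imaginary.

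The algebra $\mf k$ embeds in $\mf c\oplus\mf z_e$, for some maximal compactly embedded subalgebra $\mf c\subset\mf l_{ss}$. Its image contains $[\mf c,\mf c]$, because compact subgroups have fixed points. Let $e(L)$ be the rank of $\mf c\oplus\mf z_e$. Then $e(L)\ge\operatorname{rank}K$, and equality holds only if $\mf k$ maps onto $\mf c\oplus\mf z_e$.

Let $\mf t\subset\mf c\oplus\mf z_e$ be maximal abelian. Its weights on the composition factors of $\mf l$ are imaginary, and they have no common zero except $0$. Choose $e(L)$ independent weights. For generic $X\in\mf t$, their values at $X$ together with $2\pi\sqrt{-1}$ are rationally independent. Exponentiating a small lift of such an $X$ proves (i).

For (ii), let $\mf s\subset\mf l$ be the preimage of the sum of an Iwasawa subalgebra of $\mf l_{ss}$ and a complement of $\mf z_e$ in $\mf z$. Then $\mf s$ is solvable and $\mf l=\mf s\oplus\mf k$. Since $M$ is simply connected, $\mf s$ generates a simply transitive group. Suppose that $X\in\mf s$ has imaginary spectrum on $\mf s$. By Lemma \ref{neutral}, the same is true on $\mf l$. So its component in $\mf l_{ss}$ is nilpotent, and its component in $\mf z$ vanishes. Hence $\ad X$ is nilpotent.
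\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $N=([n/2]+1)\,|\kca_n|+1$. We use the logarithmic time $s=\log t$, and write $d(s)=\dist(e^{-s}g(e^s),\sca)$.

If the theorem fails for some $\varepsilon$, there are flows $(M_i,g_i(t))$, each having $N+1$ logarithmic times with $d_i>\varepsilon$ whose mutual distances tend to infinity. Replacing $g_i(t)$ by $g_i(t+\tau_i)$ with $\tau_i$ very small, we may assume that the flows are smooth at $t=0$. Then $d_i(s)\to0$ as $s\to-\infty$. We only use times up to the $N$-th bad one, and on that range $T_i/t\to\infty$.

Fix $\delta\le\min\{\varepsilon,\delta_0,\delta_1\}$ so small that the closed $\delta$-neighborhoods of the sets $\sca(\kappa)$ are disjoint. Let $G_i$ be the identity component of the isometry group of $M_i$. We pass to subsequences freely.

\emph{Step 1: the transitions.} Let $s_i^1$ be the first time at which $d_i=\delta$. Given $s_i^j$, let $x^j\in\xca$ be the limit of the flows rescaled at time $s_i^j$. By Proposition \ref{global} and Theorem \ref{CCZ}, there is $a_j>0$ such that $\dist(\sigma_sx^j,\sca)<\delta/2$ for $s\ge a_j$. Let $s_i^{j+1}$ be the first time after $s_i^j+a_j$ at which $d_i=\delta$. Then $s_i^{j+1}-s_i^j\to\infty$.

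For large $i$, each interval $[s_i^j,s_i^j+a_j]$ contains at most one of the chosen bad times. So $s_i^j$ exists for $j\le N$, and it is no later than the $j$-th bad time.

We have $x^j\notin\sca$. For all $s\le0$, the point $\sigma_sx^j$ lies within $\delta$ of a single set $\sca(\kappa_j)$. Since $d_i\le\delta$ on $[s_i^j+a_j,s_i^{j+1}]$, the forward limit of $x^j$ lies in $\sca(\kappa_{j+1})$.

Let $L^j$ be the identity component of the limit of the groups $G_i$ at $x^j$, and let $h_j\le[n/2]$ be the rank of its isotropy group.

\emph{Step 2: $h_{j+1}\ge e(L^j)$.} Choose $\gamma\in L^j$ as in Lemma \ref{rank}(i), with displacement less than $1$ at the base point of $\sigma_{a_j}x^j$. It is a limit of lifts of elements $\gamma_i\in G_i$. By Lemma \ref{unip}, the eigenvalues of $\Ad\gamma_i$ converge to numbers of modulus one, and $e(L^j)$ of these are multiplicatively independent. The eigenvalues of $\Ad\gamma_i$ do not depend on time.

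Fix an integer $m$. For large $i$, the spectral hypothesis of Proposition \ref{contract} holds for all $\eta\ge2^{-m}$. Apply that proposition repeatedly, starting at time $s_i^j+a_j$. Use first $\eta=1,\frac12,\dots,2^{-m}$, and from then on keep $\eta=2^{-m}$. Each step advances $s$ by an amount between $\log2$ and $\log A$.

We arrive within $\log A$ of $s_i^{j+1}$ with $\ell(\gamma_i)<2^{-m}$. By \eqref{III}, $\ell(\gamma_i)\le C(n)2^{-m}$ at time $s_i^{j+1}$. Since $m$ is arbitrary, this displacement tends to zero.

Therefore suitable conjugates of the $\gamma_i$ have lifts converging to an isometry $\gamma'$ of $x^{j+1}$ which fixes the base point. The map $\Ad\gamma'$ has $e(L^j)$ multiplicatively independent eigenvalues. So the closed group generated by $\gamma'$ contains a torus of dimension $e(L^j)$. This torus lies in the isotropy group of $L^{j+1}$.

\emph{Step 3: conclusion.} We have $h_{j+1}\ge e(L^j)\ge h_j$. If $h_{j+1}=h_j$, then $x^j$ is a solvmanifold of real type by Lemma \ref{rank}(ii), and Proposition \ref{real} gives $\kappa_{j+1}>\kappa_j$. So the $N$ pairs $(h_j,\kappa_j)$ increase strictly in the lexicographic order. But there are only $N-1$ possible pairs.
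\end{proof}

\begin{proof}[Proof of Corollary \ref{quant}]
If $T$ is finite, we use the extra interval to cover the times close to $T$. By Theorem \ref{main}, it then suffices to show that $-R\in\kca_n$ for any $x\in\sca$ which is a limit of flows with unimodular groups $G_i$ and $T_i\to\infty$.

By Lemma \ref{unip}, the limit group is unimodular, so its invariant vector fields are divergence free. The vector $H$ in (s3) defines a field which is invariant under all isometries, and its divergence is $-|H|^2$. Hence $H=0$ and $-R=\frac n2-\tr D_0$.

The derivation $D_0|_{\mf n}$ of the nilsoliton $\mf n$ is conjugate to the matrix $D$ of its stratum. So $-R=\kappa(\mf n)+\frac12(n-\dim\mf n)$, which lies in $\kca_n$.
\end{proof}

\begin{remark}\label{cycle}
The isotropy rank cannot be replaced by a continuous invariant of the rescaled metric. Consider the orthonormal basis with $[e_3,e_1]=e_2$ and $[e_3,e_2]=-a\,e_1$, where $a>0$ is small. Then $g(t)/t$ is almost flat for small $t$. Since $a=0$ gives the Heisenberg algebra, it next follows the Heisenberg soliton for a long time. Finally it becomes flat again, as does every left-invariant flow on $\widetilde{E(2)}$ (see \cite{IJ}). So $\sigma$ has homoclinic orbits. Products of such flows at widely separated scales show that $N(n)\ge2[n/3]$.
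\end{remark}

\begin{remark}
The constant $\Lambda$ comes from compactness and is not effective. We do not claim that the nearby soliton stays fixed between two transitions. When $T$ is a finite singular time, the singularity lies in the last exceptional interval, where the models are the shrinking solitons of \cite{Bo}. We make no uniform statement about the scale $T-t$ inside that interval.
\end{remark}

\end{document}
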